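\documentclass[11pt]{article}

\usepackage{amssymb, amsmath, amsthm}
\usepackage[left=1in,top=1in,right=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\bt}{{\mathbf t}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\hi}{top}
\DeclareMathOperator{\lo}{bot}

\title{Order types of line transversals:\\ a tight bound on the number of geometric permutations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A line that meets each of $n$ pairwise disjoint convex sets in $\RR^d$ arranges them in a linear order. Taken up to reversal, this order is called a \emph{geometric permutation}. It is the order type of a collinear transversal of the sets. We prove that for every fixed $d\ge 3$, the largest possible number of geometric permutations is $\Theta(n^{2d-3})$. This settles a basic problem of geometric transversal theory. The previous bounds were $\Omega(n^{d-1})$, due to Katchalski, Lewis, and Liu, and $O(n^{2d-3}\log n)$, due to Rubin, Kaplan, and Sharir, and the first of them was widely expected to be the truth.

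We also show that this expectation fails, in every dimension $d\ge3$, for semi-algebraic sets of bounded complexity. In particular, $n$ pairwise disjoint convex polytopes in $\RR^3$, each with at most eight vertices, can have $\Omega(n^3)$ geometric permutations, which is best possible.
\end{abstract}

\section{Introduction}

A \emph{transversal} of a family of sets in $\RR^d$ is a choice of one point from each set. By the same-type lemma of B\'ar\'any and Valtr \cite{BV}, finite point sets in general position can always be shrunk by a constant factor so that all of their transversals have the same order type. Fox, Pach, and Suk \cite{FPS} obtained a strong quantitative form of this lemma from two ingredients. One is their density theorem for semi-algebraic hypergraphs. The other is an upper bound on the number of order types that a transversal can have.

The second ingredient, due to Goodman and Pollack \cite{GP}, comes from counting the sign patterns of a system of polynomials. For unrestricted transversals, this method gives essentially the right answer. Much less is known when the transversal has to satisfy a geometric constraint. In this paper we solve the counting problem for the most basic constraint, which requires the chosen points to lie on a line.

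\medskip

\noindent{\bf Geometric permutations.} Let $\cK$ be a family of $n$ pairwise disjoint convex sets in $\RR^d$. A \emph{line transversal} of $\cK$ is a line that meets all of its members. It meets them in a definite order, and this order together with its reverse is a \emph{geometric permutation} of $\cK$. Let $g_d(n)$ denote the maximum number of geometric permutations of such a family.

The study of this function goes back to the 1980s. Katchalski, Lewis, and Zaks \cite{KLZ} and Edelsbrunner and Sharir \cite{ES} proved that $g_2(n)=2n-2$ for $n\ge4$. In higher dimensions, Katchalski, Lewis, and Liu \cite{KLL} constructed families with $\Omega(n^{d-1})$ geometric permutations, and Wenger \cite{W} showed that $g_d(n)=O(n^{2d-2})$. Wenger's proof is a count of sign patterns. If we separate every two sets by a hyperplane, then the order along a transversal depends only on the position of its direction with respect to these $\binom n2$ hyperplanes. Two decades later, Rubin, Kaplan, and Sharir \cite{RKS} improved the upper bound. To our knowledge, the best estimates for $d\ge 3$ have since been
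$$\Omega(n^{d-1})\le g_d(n)\le O(n^{2d-3}\log n).$$
The lower bound has been widely expected to be tight; see \cite{RKS,SS}. It is tight for balls \cite{SMS}, for fat convex sets \cite{KV}, and for transversals passing through a fixed point \cite{AS}.

Our main result improves both bounds and determines the order of magnitude of $g_d(n)$ in every dimension.

\begin{theorem}\label{main}
For every $d\ge3$ there is a constant $C=C(d)$ such that, for all $n\ge1$,
$$\left\lfloor \frac{n}{2d-3}\right\rfloor^{2d-3}\le g_d(n)\le Cn^{2d-3}.$$
\end{theorem}

Thus the answer in $\RR^3$ is cubic, not quadratic. In the language of the same-type lemma, among any $N$ line transversals of $\cK$ there are $\Omega(N/n^{2d-3})$ of the same type, and this cannot be improved.

The lower bound starts from a family of convex sets placed near a hyperbolic paraboloid. The use of this surface in lower bounds goes back to Chazelle \cite{Ch}. Aronov and Smorodinsky \cite{AS} already showed that superlinearly many pairs of sets can be neighbors in geometric permutations, refuting a conjecture of Sharir and Smorodinsky \cite{SS}. Our new ingredient is a way to fit $d-2$ independent paraboloids into $\RR^d$, so that consecutive ones share a coordinate and one coordinate of the direction remains free.

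For the upper bound we borrow from \cite{RKS} the idea of passing to a plane in which $d-2$ separating hyperplanes intersect. We use the fact, observed there, that a convex set with a point in every orthant formed by these hyperplanes must meet this plane. The recurrences of \cite{RKS}, which lose a logarithm, are replaced by a refinement of the Sauer--Shelah lemma applied to a random ordering of the sets.

\medskip

\noindent{\bf Semi-algebraic setting.} A set in $\RR^d$ is \emph{semi-algebraic of bounded complexity} if it is defined by a Boolean combination of a bounded number of polynomial inequalities of bounded degree. A recurring theme of \cite{APPRS,FPS,TY} is that such sets have far better extremal properties than arbitrary ones. Some of the polytopes used for Theorem \ref{main} have many vertices, so one may hope that the bound $O(n^{d-1})$ survives in the semi-algebraic setting. It does not.

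\begin{theorem}\label{bounded}
For every fixed $d\ge3$, there are families of $n$ pairwise disjoint convex polytopes in $\RR^d$, each with at most $8(d-2)$ vertices, that have
$$\Omega\bigl(n^{\lfloor 3(d-1)/2\rfloor}\bigr)$$
geometric permutations.
\end{theorem}

The exponent exceeds $d-1$ for all $d\ge3$. For $d=3$ it matches the upper bound in Theorem \ref{main}. For $d\ge4$ we do not know the right exponent for sets of bounded complexity. Our results place it between $\lfloor 3(d-1)/2\rfloor$ and $2d-3$.

\medskip

\noindent{\bf Organization.} Sections \ref{lower} and \ref{upper} contain the proofs of the lower and the upper bound in Theorem~\ref{main}, and can be read independently. Theorem \ref{bounded} is proved in Section \ref{semi}. We write $[m]=\{1,\ldots,m\}$. Constants hidden in the asymptotic notation depend only on $d$.

\section{Proof of the lower bound in Theorem \ref{main}}\label{lower}

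In this section and in Section \ref{semi}, the first coordinate is called $s$, and all lines are parametrized and directed by $s$. Along such a line, each of the other coordinates is an affine function of $s$, with an intercept and a slope.

Here is the plan. The lines of one ruling of a hyperbolic paraboloid can meet $2m$ convex sets in $m^2$ different orders. This configuration occupies two coordinates besides $s$, so independent copies of it give nothing better than the exponent $d-1$. However, it makes use only of the intercept of one coordinate and the slope of the other. An affine function is dominated by its intercept when $s$ is small and by its slope when $s$ is large. Hence, if the copies are placed at widely separated scales, each coordinate can serve two of them. This makes room for $d-2$ copies. One slope is left unused, and it contributes another factor of $m$.

We begin with the last step, which is a variant of a device familiar from the earlier lower bounds \cite{KLL,AS}.

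\begin{lemma}\label{plates}
Let $\cK$ be a nonempty finite family of pairwise disjoint compact convex sets in $\RR^d$, and let $\cL$ be a finite set of line transversals of $\cK$. Suppose that the slope of some coordinate $y$ takes at most $m$ values on $\cL$. Then one can add $m$ simplices to $\cK$ so that the sets remain pairwise disjoint, the lines of $\cL$ remain transversals, and any two of them on which $y$ has different slopes meet the enlarged family in different orders.
\end{lemma}

\begin{proof}
Choose numbers $\gamma_1,\ldots,\gamma_m$, none of which is one of the slopes, such that some $\gamma_c$ lies between any two different slopes. For $c=1,\ldots,m$ in turn, consider the linear function $f=y-\gamma_cs$, and let $\rho$ be larger than the maximum of $f$ on all sets present so far. Every line of $\cL$ crosses the hyperplane $f=\rho$. Add a simplex that lies in this hyperplane and contains all the crossing points. It is disjoint from the earlier sets. A line of $\cL$ meets it after all the earlier sets if its slope is larger than $\gamma_c$, and before all of them otherwise.
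\end{proof}

Denote the coordinates in $\RR^3$ by $(s,x,z)$. The hyperbolic paraboloid $z=sx$ is ruled by the lines
$$L_t(s)=(s,t,st),\qquad t\in\RR.$$
For $a,b\in[m]$ we define two polytopes, $A_a$ and $B_b$. Each of them is of the form
$$G=\conv\{L_t(\tau_G(t)):t\in[m^2]\},\qquad\text{where}\qquad \tau_{A_a}(t)=m^2+a,\quad \tau_{B_b}(t)=t+mb+\tfrac12 .$$
Note that all the values $\tau_G(t)$ lie between $1$ and $3m^2$.

\begin{lemma}\label{saddle}
The sets $A_1,\ldots,A_m,B_1,\ldots,B_m$ are pairwise disjoint, and the lines $L_t$, $t\in[m^2]$, meet them in $m^2$ different orders.
\end{lemma}

\begin{proof}
The sets $A_a$ lie in the parallel planes $s=m^2+a$, and the sets $B_b$ lie in the parallel planes $s-x=mb+\frac12$. It remains to compare $A_a$ with $B_b$. The function $z-sx$ vanishes on $A_a$. At a convex combination $\sum_t\lambda_tL_t(\tau_{B_b}(t))$, it equals
$$\sum_t\lambda_tt^2-\Bigl(\sum_t\lambda_tt\Bigr)^2,$$
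which is positive unless only one $\lambda_t$ is nonzero. So a common point of $A_a$ and $B_b$ would be one of the points $L_t(\tau_{B_b}(t))$. The first coordinate of such a point is not an integer, so it does not belong to $A_a$.

Now let $1\le t<t'\le m^2$, and write $t'=m^2+a-mb$ with $a,b\in[m]$. Then $\tau_{B_b}(t')=m^2+a+\frac12$ and $\tau_{B_b}(t)\le m^2+a-\frac12$. Thus $B_b$ comes after $A_a$ on $L_{t'}$ and before it on $L_t$.
\end{proof}

\noindent\emph{Proof of the lower bound in Theorem \ref{main}.} Set $k=d-2$ and $m=\lfloor n/(2k+1)\rfloor$. We may assume that $m\ge2$. Choose $0<\delta<1$ so that the closed $\delta$-neighborhoods of the $2m$ sets in Lemma \ref{saddle} are pairwise disjoint, and let $M>4m^4/\delta$.

Denote the coordinates in $\RR^d$ by $(s,x_0,x_1,\ldots,x_k)$. For every
$$\bt=(t_1,\ldots,t_k,t_{k+1})\in[m^2]^k\times[m],$$
put $t_0=0$ and let $\ell_\bt$ be the line given by
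$$x_j=t_j+\frac{t_{j+1}}{M^{2j+1}}\,s,\qquad j=0,1,\ldots,k.$$
For $j\in[k]$, define a linear map $\phi_j:\RR^d\to\RR^3$ by
$$\phi_j(s,x_0,\ldots,x_k)=\left(\frac{s}{M^{2j}},\ x_j,\ \frac{x_{j-1}}{M}\right).$$
At the point of $\ell_\bt$ with $s=M^{2j}\tau$, we have $x_j=t_j+t_{j+1}\tau/M$ and $x_{j-1}=t_{j-1}+Mt_j\tau$. Therefore
\begin{equation}\label{share}
\phi_j\bigl(\ell_\bt(M^{2j}\tau)\bigr)=L_{t_j}(\tau)+\frac1M\,(0,\ t_{j+1}\tau,\ t_{j-1}).
\end{equation}
If $1\le\tau\le3m^2$, then the last vector, including the factor $1/M$, has length at most $4m^4/M<\delta$.

For each $j\in[k]$ and each of the $2m$ sets $G$ in Lemma \ref{saddle}, let
$$G^{(j)}=\conv\bigl\{\ell_\bt\bigl(M^{2j}\tau_G(t_j)\bigr):\bt\in[m^2]^k\times[m]\bigr\}.$$
By (\ref{share}), the image $\phi_j(G^{(j)})$ lies in the $\delta$-neighborhood of $G$. Hence the sets $G^{(j)}$ with the same $j$ are pairwise disjoint. They are contained in the slab $M^{2j}\le s\le 3m^2M^{2j}$, and these slabs are disjoint for different $j$. So we have $2km$ pairwise disjoint polytopes, and every $\ell_\bt$ is a transversal.

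The line $\ell_\bt$ meets the sets $G^{(j)}$ in the order in which $L_{t_j}$ meets the sets $G$. By Lemma \ref{saddle}, this order determines $t_j$. Finally, the slope of $x_k$ on $\ell_\bt$ is $t_{k+1}/M^{2k+1}$, which takes $m\le n-2km$ values. By Lemma \ref{plates}, we can add $n-2km$ simplices so that the order determines $t_{k+1}$ as well.

The resulting family has $n$ members, and the lines $\ell_\bt$ meet them in $m^{2k+1}=m^{2d-3}$ different orders. No two of these are reverses of each other, because $A_1^{(1)}$ always precedes $A_2^{(1)}$. \hfill$\square$

\section{Proof of the upper bound in Theorem \ref{main}}\label{upper}

We again start with an outline. Encode each geometric permutation by a binary vector with one bit for each pair of sets. The Sauer--Shelah lemma, applied to these vectors, gives Wenger's bound. If its inductive proof is stopped one step early, we are left with $O(n^{2(d-2)})$ subproblems, one for each choice of $d-2$ pairs. The hyperplanes separating these pairs intersect in a plane, and in this plane the subproblem resembles the two-dimensional question, whose answer is linear. The permutations in a subproblem need not come from line transversals lying in the plane, and some of the sets may miss the plane altogether. Nevertheless, if the sets are listed in a random order, then the expected size of each subproblem is $O(n)$.

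\subsection{Two lemmas}

A set $\cF\subseteq\{0,1\}^N$ \emph{shatters} $T\subseteq[N]$ if the restrictions of its members to $T$ include all $2^{|T|}$ possible vectors. For nonempty $T$, call $\sigma\in\{0,1\}^{\min T-1}$ a \emph{$T$-prefix} if the members of $\cF$ that begin with $\sigma$ shatter $T$. Let $\pi_T(\cF)$ be the number of $T$-prefixes. The following lemma comes from the usual proof of the Sauer--Shelah lemma \cite{Sa,Sh}. It is closely related to the order shattering of Anstee, R\'onyai, and Sali \cite{ARS}.

\begin{lemma}\label{sauer}
For every $k\ge1$ and every $\cF\subseteq\{0,1\}^N$,
$$|\cF|\le\sum_{j=0}^{k-1}\binom Nj+\sum_{T\subseteq[N],\ |T|=k}\pi_T(\cF).$$
\end{lemma}

\begin{proof}
We use induction on $N$, the case $N=0$ being trivial. Let $\cF_1\subseteq\{0,1\}^{N-1}$ consist of the vectors that have at least one extension in $\cF$, and let $\cF_2$ consist of those that have two. Then $|\cF|=|\cF_1|+|\cF_2|$. For nonempty $T\subseteq[N-1]$, we have
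$$\pi_T(\cF_1)=\pi_T(\cF)\qquad\text{and}\qquad\pi_T(\cF_2)\le\pi_{T\cup\{N\}}(\cF).$$
Apply the induction hypothesis to $\cF_1$ with parameter $k$. If $k=1$, we are done, since $|\cF_2|=\pi_{\{N\}}(\cF)$. If $k\ge2$, apply the hypothesis also to $\cF_2$ with parameter $k-1$, and add the two bounds using Pascal's identity.
\end{proof}

The second lemma is the envelope argument that underlies the planar case \cite{ES}. Let $S_i$, $i\in Y$, be finitely many pairwise disjoint nonempty compact convex sets in the $(x,y)$-plane. For a slope $\theta\in\RR$, put
$$\hi_i(\theta)=\max_{(x,y)\in S_i}(y-\theta x),\qquad \lo_i(\theta)=\min_{(x,y)\in S_i}(y-\theta x).$$
Call $\theta$ \emph{critical} for $Y$ if $\max_i\lo_i(\theta)$ or $\min_i\hi_i(\theta)$ is attained by more than one index. If $\theta$ is not critical, let $\alpha(\theta)$ be the index maximizing $\lo_i(\theta)$, and let $\beta(\theta)$ be the index minimizing $\hi_i(\theta)$. If a line of slope $\theta$ has some $S_i$ strictly above it, then $S_{\alpha(\theta)}$ is also strictly above it. The same holds for $S_{\beta(\theta)}$ with ``below'' in place of ``above''. Let $E(Y)$ be the set of all pairs $\{\alpha(\theta),\beta(\theta)\}$, where $\theta$ is not critical and $\alpha(\theta)\ne\beta(\theta)$. We put $E(\emptyset)=\emptyset$.

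\begin{lemma}\label{envelope}
There are at most $4|Y|$ critical slopes, $\alpha$ and $\beta$ are constant on every interval free of critical slopes, and $|E(Y)|\le4|Y|$.
\end{lemma}

\begin{proof}
Let $H_i(v)=\max_{p\in S_i}\langle v,p\rangle$, so that $\hi_i(\theta)=H_i(-\theta,1)$ and $\lo_i(\theta)=-H_i(\theta,-1)$. Given $i\ne j$, choose a unit vector $w$ with $\max_{p\in S_i}\langle w,p\rangle<\min_{p\in S_j}\langle w,p\rangle$. For all $v$ and all $t>0$,
$$H_i(v+tw)-H_i(v)\le t\max_{p\in S_i}\langle w,p\rangle<t\min_{p\in S_j}\langle w,p\rangle\le H_j(v+tw)-H_j(v).$$
Thus $H_j-H_i$ is strictly increasing along every line with direction $w$. It is also positively homogeneous, positive at $w$, and negative at $-w$. Hence it has exactly two zeros on the unit circle, and it changes sign at both.

It follows that $\hi_i-\hi_j$ has at most two zeros and changes sign at each of them. The slopes at which $\min_i\hi_i$ is attained more than once therefore cut $\RR$ into finitely many intervals. Each interval has a single minimizer, adjacent intervals have different minimizers, and the sequence of minimizers has no subsequence of the form $i,j,i,j$. Such a sequence has length at most $2|Y|-1$; this is the standard bound for Davenport--Schinzel sequences of order two \cite{SA}. The same argument applies to $\max_i\lo_i$. So there are at most $4|Y|-4$ critical slopes, and the lemma follows.
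\end{proof}

\subsection{Counting prefixes}

Let $K_1,\ldots,K_n$ be pairwise disjoint convex sets in $\RR^d$, and set $k=d-2$. Choose one line transversal for each geometric permutation, and let $\cL$ be the set of these lines. We may assume that none of them is orthogonal to the first coordinate axis. Direct each $\ell\in\cL$ by its direction vector $u(\ell)$ with first coordinate $1$. For every $i$, choose a point $p_i(\ell)\in K_i\cap\ell$. Replacing $K_i$ by the convex hull of the points $p_i(\ell)$, $\ell\in\cL$, we may assume that $K_i$ is compact.

For $i\ne j$, fix an affine function $h_{ij}=-h_{ji}$ that is negative on $K_i$ and positive on $K_j$, and let $\bar h_{ij}$ be its linear part. If $K_i$ precedes $K_j$ on $\ell$, then $h_{ij}$ increases along $\ell$. This gives the following.

\begin{observation}\label{monotone}
Suppose that $K_i$ precedes $K_j$ on $\ell\in\cL$. Then $\bar h_{ij}(u(\ell))>0$. Moreover, $h_{ij}(p_r(\ell))>0$ if $r=j$ or $K_r$ follows $K_j$ on $\ell$, and $h_{ij}(p_r(\ell))<0$ if $r=i$ or $K_r$ precedes $K_i$ on $\ell$.
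\end{observation}

Choose a uniformly random ranking of the indices $1,\ldots,n$. List the $N=\binom n2$ pairs of indices lexicographically with respect to this ranking: first all pairs containing the first-ranked index, then all remaining pairs containing the second-ranked index, and so on. Encode $\ell\in\cL$ by the vector in $\{0,1\}^N$ that records, for each pair $\{i,j\}$ in this list, which of $K_i$ and $K_j$ comes first on $\ell$. Let $\cF$ be the set of these vectors. Then $|\cF|=|\cL|$.

\begin{lemma}\label{key}
For every fixed set $T$ of $k$ pairs of indices, $\EE\,\pi_T(\cF)\le(2d+14)n$.
\end{lemma}

\begin{proof}
Whether $\cF$ shatters $T$ does not depend on the ranking. We may assume that it does, as otherwise $\pi_T(\cF)=0$. We will use the following simple fact: a set that meets every open orthant of $\RR^k$ contains the origin in its convex hull. Indeed, every nonzero linear function is negative on some open orthant.

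\medskip

\noindent\emph{Step 1: The plane.} For each pair $e=\{a,b\}\in T$, let $h_e$ be one of $h_{ab}$ and $h_{ba}$. By Observation \ref{monotone}, the vectors $(\bar h_e(u(\ell)))_{e\in T}$, $\ell\in\cL$, meet every open orthant of $\RR^k$. So the functions $\bar h_e$ are linearly independent, and
$$\Pi=\{p\in\RR^d:h_e(p)=0\text{ for all }e\in T\}$$
is a two-dimensional plane. Some convex combination of the vectors $u(\ell)$ is parallel to $\Pi$, so the first coordinate of $\RR^d$ is not constant on $\Pi$. Fix affine coordinates $(x,y)$ in $\Pi$, where $x$ is this first coordinate.

Let $V$ be the set of indices that occur in the pairs of $T$, so $|V|\le2k$, and let $X=[n]\setminus V$. Put
$$S_i=K_i\cap\Pi,\qquad Z=\{i\in X:S_i=\emptyset\}.$$
For $Y\subseteq X$, let $E(Y)$ be the set of pairs from Lemma \ref{envelope} for the sets $S_i$, $i\in Y\setminus Z$. None of these objects depends on the ranking.

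Let $R\subseteq X$ be the set of indices ranked before all elements of $V$. Call a pair \emph{early} if it comes before all pairs of $T$ in our list. Every pair that meets $R$ is early, and every other early pair meets $V$. A $T$-prefix $\sigma$ specifies the order of each early pair. For an early pair $\{i,j\}$, write $i<_\sigma j$ if $\sigma$ says that $K_i$ precedes $K_j$. In particular, every $r\in R$ is comparable in this sense with every other index.

\medskip

\noindent\emph{Step 2: A direction and some points for each prefix.} Let $\sigma$ be a $T$-prefix. There is a set $\cL_\sigma$ of $2^k$ lines of $\cL$ that agree with $\sigma$ and realize all possible orders of the pairs in $T$. As in Step 1, some convex combination $u$ of their direction vectors is parallel to $\Pi$. In the coordinates of $\Pi$, we have $u=(1,\theta(\sigma))$ for some number $\theta(\sigma)$. By Observation \ref{monotone},
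\begin{equation}\label{direction}
i<_\sigma j\quad\Longrightarrow\quad \bar h_{ij}\bigl(1,\theta(\sigma)\bigr)>0.
\end{equation}

Let $r\in R$ and $e=\{a,b\}\in T$. Both orders of $K_a$ and $K_b$ occur on the lines of $\cL_\sigma$, so $\sigma$ cannot place $r$ between $a$ and $b$. Hence $K_r$ follows both sets on all of these lines, or precedes both on all of them. By Observation \ref{monotone}, the sign of $h_{ab}(p_r(\ell))$ for $\ell\in\cL_\sigma$ is determined by the order of $K_a$ and $K_b$ on $\ell$, and the two orders give opposite signs. Therefore the vectors $(h_e(p_r(\ell)))_{e\in T}$, $\ell\in\cL_\sigma$, meet every open orthant, and some convex combination $q_r(\sigma)$ of the points $p_r(\ell)$, $\ell\in\cL_\sigma$, lies in $\Pi$. Thus $q_r(\sigma)\in S_r$. In particular,
\begin{equation}\label{nonempty}
R\cap Z=\emptyset\quad\text{whenever a $T$-prefix exists.}
\end{equation}
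Another application of Observation \ref{monotone} shows that if $i<_\sigma j$ and $r\in R$, then
\begin{equation}\label{sides}
\begin{array}{ll}
h_{ij}(q_r(\sigma))>0&\text{ if }r=j\text{ or }j<_\sigma r,\\[2pt]
h_{ij}(q_r(\sigma))<0&\text{ if }r=i\text{ or }r<_\sigma i.
\end{array}
\end{equation}

\medskip

\noindent\emph{Step 3: Consecutive prefixes.} By (\ref{direction}), the number $\theta(\sigma)$ determines $\sigma$. Sort the $T$-prefixes by increasing $\theta(\sigma)$, and call the passage from one prefix $\sigma$ to the next prefix $\sigma'$ a \emph{move}. We say that the move \emph{inverts} the early pair $\{i,j\}$, and we write $i\to j$, if $i<_\sigma j$ and $j<_{\sigma'}i$. Every move inverts at least one pair. Since $\bar h_{ij}(1,\theta)$ is an affine function of $\theta$, every pair is inverted by at most one move.

Fix a move from $\sigma$ to $\sigma'$, and let $J$ be the open interval $(\theta(\sigma),\theta(\sigma'))$. Suppose that $i\to j$. By (\ref{direction}), the function $\bar h_{ij}(1,\theta)$ is positive at the left end of $J$ and negative at the right end. Hence the equation $h_{ij}=0$ defines a line $\lambda_{ij}$ in $\Pi$ whose slope belongs to $J$, and $h_{ij}$ is negative above this line. In particular, $S_i$ lies strictly above $\lambda_{ij}$ and $S_j$ lies strictly below it. We claim that for every $r\in R$:
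\begin{enumerate}
\item[(a)] if $S_r$ lies strictly above $\lambda_{ij}$, then $r\to j$;
\item[(b)] if $S_r$ lies strictly below $\lambda_{ij}$, then $i\to r$.
\end{enumerate}
In case (a), the function $h_{ij}$ is negative at both $q_r(\sigma)$ and $q_r(\sigma')$. By the first line of (\ref{sides}), we have $r\ne j$ and $r<_\sigma j$. If we had $r<_{\sigma'}j$, then the second line of (\ref{sides}), applied to $j<_{\sigma'}i$, would give $h_{ji}(q_r(\sigma'))<0$, a contradiction. Hence $j<_{\sigma'}r$, which proves (a).

In case (b), the function $h_{ij}$ is positive at both points. The second line of (\ref{sides}) gives $r\ne i$ and $i<_\sigma r$. The first line, applied to $j<_{\sigma'}i$, rules out $i<_{\sigma'}r$. This proves (b).

\medskip

\noindent\emph{Step 4: Charging the moves.} Assume that a $T$-prefix exists. Define four sets of pairs:
\begin{itemize}
\item $W_1$ is the set of all pairs that meet $V$;
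\item $W_2=E(R)$;
\item $W_3$ is the set of all pairs $\{i,r\}$ with $i\in Z$ and $r\in R$;
\item $W_4$ is the set of all pairs $\{i,r\}$ with $i\in X\setminus R$, $r\in R$, and $\{i,r\}\in E(R\cup\{i\})$.
\end{itemize}
By Lemma \ref{envelope}, there are at most $4n$ moves whose interval $J$ contains a slope that is critical for $R$. We show that every other move inverts a pair in $W_1\cup W_2\cup W_3\cup W_4$.

Consider such a move, and suppose that it inverts no pair in $W_1$. Then it inverts a pair $i\to j$ that meets $R$ and is contained in $X$. Let $\alpha,\beta\in R$ be the constant values on $J$ of the functions $\alpha(\theta)$ and $\beta(\theta)$ for the sets $S_r$, $r\in R$.

Suppose first that we can choose this pair with $i,j\in R$. As $S_i$ is strictly above $\lambda_{ij}$, so is $S_\alpha$, and (a) gives $\alpha\to j$. As $S_j$ is strictly below $\lambda_{\alpha j}$, so is $S_\beta$, and (b) gives $\alpha\to\beta$. Thus the move inverts the pair $\{\alpha,\beta\}\in W_2$.

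Suppose now that no pair contained in $R$ is inverted, and that $j\in R$ and $i\in X\setminus R$. As $S_j$ is strictly below $\lambda_{ij}$, so is $S_\beta$, and (b) gives $i\to\beta$. If $i\in Z$, then $\{i,\beta\}\in W_3$. So assume that $S_i$ is nonempty. No set $S_r$ with $r\in R$ is strictly above $\lambda_{i\beta}$, since otherwise (a) would give $r\to\beta$. On the other hand, $S_i$ is strictly above this line and $S_\beta$ is strictly below it. Hence, at the slope of $\lambda_{i\beta}$, the index $i$ is the unique maximizer of $\lo$ in $R\cup\{i\}$, and $\beta$ is the unique minimizer of $\hi$ in $R\cup\{i\}$. This means that $\{i,\beta\}\in W_4$.

The remaining case, $i\in R$ and $j\in X\setminus R$, is symmetric. Here (a) gives $\alpha\to j$, and (b) shows that no $S_r$ with $r\in R$ is strictly below $\lambda_{\alpha j}$. Hence $\{\alpha,j\}\in W_3\cup W_4$.

No pair is inverted twice, and we have $|W_1|\le2kn$ and $|W_2|\le4n$. Taking (\ref{nonempty}) into account, we obtain for every ranking
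\begin{equation}\label{total}
\pi_T(\cF)\le 1+(2k+8)n+|Z||R|\cdot\mathbf 1[R\cap Z=\emptyset]+|W_4|.
\end{equation}

\medskip

\noindent\emph{Step 5: Averaging.} We bound the last two terms by the double counting that is standard in random sampling \cite{CS}. Condition on $|R|=\rho$. Then $R$ is a uniformly random $\rho$-element subset of $X$. If $\rho=|X|$, both terms vanish. Otherwise, let $Y$ be a uniformly random $(\rho+1)$-element subset of $X$. For every nonnegative function $\psi$,
$$\EE\sum_{i\in X\setminus R}\psi(R\cup\{i\},i)=\frac{|X|-\rho}{\rho+1}\ \EE\sum_{i\in Y}\psi(Y,i).$$
First take $\psi(Y,i)=\rho\cdot\mathbf 1[Y\cap Z=\{i\}]$. The sum on the left is then $|Z||R|\cdot\mathbf 1[R\cap Z=\emptyset]$, and the sum on the right is at most $\rho$. So this term has expectation at most $n$. Next let $\psi(Y,i)$ be the number of pairs in $E(Y)$ that contain $i$. The sum on the left is $|W_4|$, and the sum on the right is $2|E(Y)|\le8(\rho+1)$. So $\EE|W_4|\le8n$. By (\ref{total}),
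$$\EE\,\pi_T(\cF)\le1+(2k+17)n\le(2d+14)n.\qedhere$$
\end{proof}

\noindent\emph{Proof of the upper bound in Theorem \ref{main}.} Apply Lemma \ref{sauer} with $k=d-2$ and $N=\binom n2$, and take expectations over the ranking. By Lemma \ref{key}, the number of geometric permutations is
$$|\cF|\le\sum_{j=0}^{d-3}\binom Nj+(2d+14)\,n\binom N{d-2}=O(n^{2d-3}).$$
This finishes the proof of Theorem \ref{main}. \hfill$\square$

\section{Geometric permutations of semi-algebraic sets}\label{semi}

The polygons $B_b$ of Section \ref{lower} have many vertices. To prove Theorem \ref{bounded}, we replace Lemma \ref{saddle} by a different configuration, in which the transversals do not lie on the paraboloid $z=sx$. Each of them stays close to a ruling and dips under the surface along a short interval. The order records both the ruling and the position of the dip.

\begin{lemma}\label{dip}
For every $m\ge1$, there are pairwise disjoint convex polytopes $A_0,\ldots,A_m,B_1,\ldots,B_m$ in the slab $-m\le s\le2m$ of $\RR^3$, each with at most eight vertices, and there are line transversals $\ell_{a,c,e}$, $(a,c,e)\in[m]^3$, with the following properties.
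\begin{enumerate}
\item[(i)] The order in which $\ell_{a,c,e}$ meets the polytopes determines $a$ and $c$, and $A_0$ always precedes $A_1$.
\item[(ii)] The slope of $x$ on $\ell_{a,c,e}$ depends only on $e$, and it is different for different values of $e$.
\end{enumerate}
\end{lemma}

\begin{proof}
Set $M=8m$ and $t_c=M^{2c}$ for $c\in[m]$. For $b\in[m]$, consider the following segments on the paraboloid, each described by its coordinates $s$ and $x$:
$$\begin{array}{lll}
P_b:& 0\le s\le m,& x=t_b,\\[2pt]
P_b^-:& s=b-m-1,& t_{b+1}\le x\le t_m,\\[2pt]
P_b^+:& s=b+m,& t_1\le x\le t_{b-1}.
\end{array}$$
Here $P_m^-$ and $P_1^+$ are empty, and a segment may be a single point. The ruling $L_{t_c}$ contains $P_c$, meets $P_b^-$ for every $b<c$, and meets $P_b^+$ for every $b>c$.

We need two families of affine functions. For $b\in[m-1]$, let $\eta_b^+=b+m+\frac12$ and $\eta_b^-=b-m-\frac12$, and define
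$$f_b=s-\eta_b^++M^{-2b-1}(z-\eta_b^-x).$$
On the ruling $L_{t_c}$ we have
$$f_b=(s-\eta_b^+)+M^{2(c-b)-1}(s-\eta_b^-).$$
If $s$ is an integer between $-m$ and $2m$, then both $|s-\eta_b^+|$ and $|s-\eta_b^-|$ lie between $\frac12$ and $3m+\frac12$. By the choice of $M$, the sign of $f_b$ at such a point is that of $s-\eta_b^+$ if $c\le b$, and that of $s-\eta_b^-$ if $c>b$. All endpoints of our segments are points of this kind. Checking them, we find that
\begin{equation}\label{bb}
f_b<0\ \text{ on }P_b\cup P_b^-\cup P_b^+,\qquad f_b>0\ \text{ on }P_{b'}\cup P_{b'}^-\cup P_{b'}^+\ \text{ for all }b'>b.
\end{equation}
Next, for $0\le i\le m$ and $b\in[m]$, define
$$h_{i,b}=z-ix-t_bs+it_b.$$
On the paraboloid, $h_{i,b}=(s-i)(x-t_b)$. Thus $h_{i,b}$ vanishes on $P_b$, and
\begin{equation}\label{ab}
h_{i,b}<0\ \text{ on }P_b^-\cup P_b^+.
\end{equation}

Enclose each nonempty segment $P_b^\pm$ in the relative interior of a triangle $Q_b^\pm$ lying in the same plane $s=\mathrm{const}$. Take the triangle so close to the segment that (\ref{bb}) and (\ref{ab}) remain valid for it. Let $Q_b=P_b-(0,0,\varepsilon)$, where $\varepsilon>0$ is sufficiently small, and put
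$$B_b=\conv(Q_b\cup Q_b^-\cup Q_b^+).$$
Then $B_b$ has at most eight vertices. By (\ref{bb}), the sets $B_b$ are pairwise disjoint. Moreover, $h_{i,b}=-\varepsilon$ on $Q_b$, so (\ref{ab}) shows that $h_{i,b}<0$ on all of $B_b$.

For $(a,c,e)\in[m]^3$, write $\bar a=a-\frac12$, and let $\ell_{a,c,e}$ be the line
$$x=t_c-4e\varepsilon(s-\bar a),\qquad z=t_cs-4e\varepsilon\,\bar a(s-\bar a)-\varepsilon .$$
Property (ii) is clear. Along this line,
$$z-sx=4e\varepsilon(s-\bar a)^2-\varepsilon,$$
which is nonnegative whenever $s$ is an integer. Hence, for $0\le i\le m$, the line crosses the plane $s=i$ in the half-plane $z\ge ix$. Let $A_i$ be a triangle in this half-plane that contains all $m^3$ crossing points. The triangles $A_i$ lie in parallel planes. On $A_i$ we have $h_{i,b}=z-ix\ge0$, so $A_i$ is also disjoint from every $B_b$.

At $s=\bar a$, the line $\ell_{a,c,e}$ passes through $Q_c$. As $\varepsilon\to0$, it tends to $L_{t_c}$. So, for small $\varepsilon$, it meets $Q_b^-$ for all $b<c$ and $Q_b^+$ for all $b>c$. Therefore it is a transversal. It meets the sets $B_b$ with $b<c$ before $A_0$, the sets $B_b$ with $b>c$ after $A_m$, and $B_c$ between $A_{a-1}$ and $A_a$. This proves (i).
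\end{proof}

\noindent\emph{Proof of Theorem \ref{bounded}.} Let $p=\lfloor(d-1)/2\rfloor$. Denote the coordinates in $\RR^d$ by $s,x_1,z_1,\ldots,x_p,z_p$, followed by one more coordinate $y$ if $d$ is even. For each $j\in[p]$, take a copy of the configuration of Lemma \ref{dip} in the coordinates $(s,x_j,z_j)$, translated by $4mj$ along the $s$-axis. Let $\cL$ consist of all lines in $\RR^d$ whose projection to the coordinates $(s,x_j,z_j)$ is, for every $j$, one of the $m^3$ lines of the $j$th copy. If $d$ is even, we also require that $y=e_0s$ for some $e_0\in[m]$. Then
$$|\cL|=m^{d-1+p}=m^{\lfloor3(d-1)/2\rfloor}.$$

Replace every polytope of the $j$th copy by its product with a simplex in the remaining $d-3$ coordinates. Take these simplices so large that every line of $\cL$ meets all the products. Each product has at most $8(d-2)$ vertices. Products from the same copy are disjoint by Lemma \ref{dip}, and products from different copies lie in disjoint slabs.

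Now apply Lemma \ref{plates} to each of the coordinates $x_1,\ldots,x_p$, and also to $y$ if $d$ is even. Each application adds $m$ simplices with $d\le8(d-2)$ vertices. By properties (i) and (ii), the lines of $\cL$ meet the resulting family in different orders, no two of which are reverses of each other. The family has $O(m)$ members. Given $n$, we take $m$ as large as possible so that there are at most $n$ members, and we use Lemma \ref{plates} once more to bring their number up to $n$. Then $m=\Omega(n)$ for large $n$, and the theorem follows. \hfill$\square$

\begin{thebibliography}{99}

\bibitem{APPRS} N.~Alon, J.~Pach, R.~Pinchasi, R.~Radoi\v{c}i\'c, and M.~Sharir, \emph{Crossing patterns of semi-algebraic sets}, J. Combin. Theory Ser. A, \textbf{111} (2005), pp.~310--326.

\bibitem{ARS} R.~P.~Anstee, L.~R\'onyai, and A.~Sali, \emph{Shattering news}, Graphs Combin., \textbf{18} (2002), pp.~59--73.

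\bibitem{AS} B.~Aronov and S.~Smorodinsky, \emph{Geometric permutations induced by line transversals through a fixed point}, Discrete Comput. Geom., \textbf{34} (2005), pp.~285--294.

\bibitem{BV} I.~B\'ar\'any and P.~Valtr, \emph{A positive fraction Erd\H os--Szekeres theorem}, Discrete Comput. Geom., \textbf{19} (1998), pp.~335--342.

\bibitem{Ch} B.~Chazelle, \emph{Convex partitions of polyhedra: a lower bound and worst-case optimal algorithm}, SIAM J. Comput., \textbf{13} (1984), pp.~488--507.

\bibitem{CS} K.~L.~Clarkson and P.~W.~Shor, \emph{Applications of random sampling in computational geometry, II}, Discrete Comput. Geom., \textbf{4} (1989), pp.~387--421.

\bibitem{ES} H.~Edelsbrunner and M.~Sharir, \emph{The maximum number of ways to stab $n$ convex nonintersecting sets in the plane is $2n-2$}, Discrete Comput. Geom., \textbf{5} (1990), pp.~35--42.

\bibitem{FPS} J.~Fox, J.~Pach, and A.~Suk, \emph{A polynomial regularity lemma for semialgebraic hypergraphs and its applications in geometry and property testing}, SIAM J. Comput., \textbf{45} (2016), pp.~2199--2223.

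\bibitem{GP} J.~E.~Goodman and R.~Pollack, \emph{Upper bounds for configurations and polytopes in $\RR^d$}, Discrete Comput. Geom., \textbf{1} (1986), pp.~219--227.

\bibitem{KLL} M.~Katchalski, T.~Lewis, and A.~Liu, \emph{The different ways of stabbing disjoint convex sets}, Discrete Comput. Geom., \textbf{7} (1992), pp.~197--206.

\bibitem{KLZ} M.~Katchalski, T.~Lewis, and J.~Zaks, \emph{Geometric permutations for convex sets}, Discrete Math., \textbf{54} (1985), pp.~271--284.

\bibitem{KV} M.~J.~Katz and K.~R.~Varadarajan, \emph{A tight bound on the number of geometric permutations of convex fat objects in $\RR^d$}, Discrete Comput. Geom., \textbf{26} (2001), pp.~543--548.

\bibitem{RKS} N.~Rubin, H.~Kaplan, and M.~Sharir, \emph{Improved bounds for geometric permutations}, SIAM J. Comput., \textbf{41} (2012), pp.~367--390.

\bibitem{Sa} N.~Sauer, \emph{On the density of families of sets}, J. Combin. Theory Ser. A, \textbf{13} (1972), pp.~145--147.

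\bibitem{SA} M.~Sharir and P.~K.~Agarwal, \emph{Davenport--Schinzel Sequences and Their Geometric Applications}, Cambridge University Press, 1995.

\bibitem{SS} M.~Sharir and S.~Smorodinsky, \emph{On neighbors in geometric permutations}, Discrete Math., \textbf{268} (2003), pp.~327--335.

\bibitem{Sh} S.~Shelah, \emph{A combinatorial problem; stability and order for models and theories in infinitary languages}, Pacific J. Math., \textbf{41} (1972), pp.~247--261.

\bibitem{SMS} S.~Smorodinsky, J.~S.~B.~Mitchell, and M.~Sharir, \emph{Sharp bounds on geometric permutations of pairwise disjoint balls in $\RR^d$}, Discrete Comput. Geom., \textbf{23} (2000), pp.~247--259.

\bibitem{TY} J.~Tidor and H.-H.~H.~Yu, \emph{Multilevel polynomial partitioning and semialgebraic hypergraphs: regularity, Tur\'an, and Zarankiewicz results}, arXiv:2407.20221.

\bibitem{W} R.~Wenger, \emph{Upper bounds on geometric permutations for convex sets}, Discrete Comput. Geom., \textbf{5} (1990), pp.~27--33.

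\end{thebibliography}

\end{document}
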